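\documentclass[11pt,reqno]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}
\newtheorem{maincor}[mainth]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fH}{\mathfrak H}
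\newcommand{\fm}{\mathfrak m}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Singular quotients of abelian varieties in characteristic $p$]{A Numerical Characterization of Singular Quotients\\ of Abelian Varieties in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex projective klt variety whose first two orbifold Chern classes vanish is the quotient of an abelian variety by a finite group acting freely in codimension one. We prove the counterpart of this theorem in every characteristic $p>0$, for strongly $F$-regular varieties and for klt varieties with a log resolution. Two conditions which are automatic in characteristic zero must be added: the tangent sheaf is semistable, and the variety is an orbifold in codimension two. No ordinarity or global Frobenius splitting is assumed.
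\end{abstract}

\maketitle

\section{Introduction}

\subsection{The uniformization problem}
Abelian varieties and their finite quotients are the flat objects of algebraic geometry, and it is a classical problem to recognize them from numerical data. Over the complex numbers, it follows from Yau's theorem \cite{Yau78} that a projective manifold $X$ of dimension $n$ with $K_X\equiv0$ and $c_2(X)\cdot H^{n-2}=0$, where $H$ is ample, has an abelian variety as a finite \'etale cover.

The varieties produced by the Minimal Model Program are singular. For them the statement was established by Shepherd-Barron and Wilson for canonical threefolds \cite{SBW94}, by Greb, Kebekus and Peternell for klt varieties which are smooth in codimension two \cite{GKP16}, and by Lu and Taji for all klt varieties \cite{LT18}. In this setting $c_2$ is an orbifold Chern class, and the cover is only \emph{quasi-\'etale}, that is, \'etale in codimension one. A striking part of the conclusion is that an intersection number computed on a general surface in $X$ forces all singularities, of any codimension, to be quotient singularities. All these proofs rest on K\"ahler--Einstein metrics, which leaves the following question.

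\begin{question}\label{question}
In characteristic $p>0$, do vanishing Chern classes characterize the quasi-\'etale quotients of abelian varieties among varieties with mild singularities and semistable tangent sheaf?
\end{question}

\subsection{Uniformization in positive characteristic}
The known results are closely tied to ordinarity. Mehta and Srinivas \cite{MS87} proved that a smooth ordinary projective variety with trivial tangent bundle is an \'etale quotient of an abelian variety. Ejiri and Yoshikawa \cite{EY23} obtained the same conclusion for smooth globally $F$-split varieties with numerically flat tangent bundle. Whether the splitting is needed was asked by Kanemitsu and Watanabe \cite[Question 1.8]{KW20}. In the same direction, Li \cite[Conjecture 4.1]{Li10} conjectured that for $p\geq5$ a smooth projective variety with trivial tangent bundle is an abelian variety; see \cite{Jos16,RS25} for partial results and for Igusa's examples in characteristics $2$ and $3$. For singular varieties the closest work is due to Langer \cite{Lan26}. In the $F$-split setting he obtains a quasi-\'etale abelian cover, provided that some smooth quasi-\'etale cover is already known to exist.

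Our main result answers Question \ref{question}. The terminology is recalled in Section \ref{sec.quot}.

\begin{mainth}\label{main}
Let $X$ be a normal projective variety of dimension $n\geq2$ over an algebraically closed field of characteristic $p>0$, and let $H$ be an ample divisor. Assume that $X$ is strongly $F$-regular, or that it is klt with a log resolution. Then the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item there is a quasi-\'etale cover $A\to X$ with $A$ an abelian variety;
\item $K_X\equiv0$, the sheaf $T_X$ is slope $H$-semistable, $X$ is an orbifold in codimension two, and $\hat c_2(X)\cdot H^{n-2}=0$.
\end{enumerate}
\end{mainth}

\begin{maincor}\label{cor}
Let $X$ be as in Theorem \ref{main}, with $p\geq5$. If $X$ is smooth in codimension two and $T_X\simeq\cO_X^{\oplus n}$, then $X$ is an abelian variety. In particular, it is smooth.
\end{maincor}

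For smooth $X$, these statements answer the question of Kanemitsu and Watanabe and confirm Li's conjecture.

The proof is based on a substitute for the translations of a flat manifold. Under (ii), the universal Nori cover of $X_{\reg}$ is a perfect scheme. Conjugating the connected part $G$ of its structure group by the powers of Frobenius, we obtain an $n$-dimensional perfect formal group $\Pi$. This group acts on the cover, and also on the normalization of $X$ in it.

As in \cite{GKP16}, we first look for a smooth quasi-\'etale cover. We use neither a finiteness theorem for local fundamental groups nor a Lipman--Zariski theorem. Instead, we show that the points with nontrivial stabilizer in $\Pi$ define an ideal which is stable under all differential operators. For strongly $F$-regular varieties this contradicts the $D$-simplicity observed by Smith \cite{Smi95}. For klt varieties it contradicts a Jacobian estimate for log discrepancies, of the kind underlying Temkin's K\"ahler seminorm \cite{Tem16}. So the action is free, and its orbits provide smooth charts.

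We then prove that $\Pi$ has no $p$-torsion, by an argument in the style of Smith theory, and that $G$ has infinite abelianization, by a count modelled on the theory of contraction groups (see \cite{GW21}). This produces a $p$-divisible group. Its monodromy is controlled through crystalline companions, following the idea of Koshikawa \cite{Kos17}, and an analysis of the Albanese morphism ends the proof. The three preprints \cite{EP23,Ked20,Hyp26} are needed only for this last part.

Section \ref{sec.quot} contains the definitions and the easy implication of Theorem \ref{main}. Section \ref{sec.prel} collects what we need on flat bundles and local systems. We construct $\Pi$ in Section \ref{sec.nori}, use it in Section \ref{sec.sing} to remove the singularities, and complete the proof in Section \ref{sec.proof}.

\section{Quasi-\'etale quotients of abelian varieties}\label{sec.quot}
\noindent This section fixes the terminology of Theorem \ref{main} and discusses its hypotheses. Varieties are irreducible, and $F$ is the absolute Frobenius. The notation $K_X\equiv0$ includes the requirement that $K_X$ is $\bQ$-Cartier. A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties which is \'etale in codimension one.

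\begin{definition}\label{def.sing}
A normal variety $X$ is \emph{strongly $F$-regular} if, for every affine open set $\Spec B$ and every nonzero $f\in B$, there are $e\geq1$ and a $B^{p^e}$-linear map $B\to B^{p^e}$ sending $f$ to $1$.

It is \emph{klt with a log resolution} if $K_X$ is $\bQ$-Cartier and there are a projective birational morphism $\mu\colon Y\to X$, with $Y$ smooth, and a simple normal crossing divisor $E=\sum E_i$ containing $\mu^{-1}(\Sing X)$, such that $K_Y=\mu^*K_X+\sum a_iE_i$ with all $a_i>-1$.
\end{definition}

\begin{definition}\label{def.orb}
A normal projective variety $X$ is an \emph{orbifold in codimension two} if there are an open set $X^\circ\supset X_{\reg}$ whose complement has codimension at least three, a smooth irreducible Deligne--Mumford stack $\cU$, and a proper quasi-finite morphism $\cU\to X^\circ$ which is an isomorphism over $X_{\reg}$.
\end{definition}

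Stabilizers of order divisible by $p$ are allowed. By \cite[Th\'eor\`eme 16.6]{LMB00}, there is a finite surjective morphism $\nu\colon Y\to X$ from a normal variety such that $Y^\circ=\nu^{-1}(X^\circ)\to X^\circ$ factors through $\cU$. For $m\gg0$, a general complete intersection surface $S$ of members of $|m\nu^*H|$ lies in $Y^\circ$, and one sets
\[
\hat c_2(X)\cdot H^{n-2}=\frac{c_2(T_{\cU}|_S)}{m^{n-2}\deg\nu}.
\]
If $X$ is smooth in codimension two, then $\cU=X_{\reg}$ and this is the usual Chern number.

\begin{proposition}\label{easy}
Suppose that $X$ has a quasi-\'etale cover by an abelian variety. Then $X=A/\Sigma$ for an abelian variety $A$ and a finite group $\Sigma$ acting freely in codimension one, and condition \textup{(ii)} of Theorem \ref{main} holds.
\end{proposition}
\begin{proof}
By purity of the branch locus, the Galois closure $A$ of the cover is \'etale over an abelian variety. Hence it is an abelian variety, by the Serre--Lang theorem. The reflexive pull-back of $T_X$ to $A$ is trivial, so $T_X$ is semistable and $K_X$ is torsion. The stack $\cU=[A/\Sigma]$ is isomorphic to $X$ over $X_{\reg}$, again by purity. Taking $Y=A$ gives $\hat c_2(X)\cdot H^{n-2}=0$.
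\end{proof}

\begin{remark}
Over $\mathbb C$, a klt variety with $K_X\equiv0$ has semistable tangent sheaf and is an orbifold in codimension two. In characteristic $p$ neither condition can be dropped. Quasi-hyperelliptic surfaces are smooth with $K\equiv0$ and $c_2=0$, but they contain rational curves. In characteristic $2$, the canonical cover of a general classical Enriques surface has trivial tangent sheaf and twelve $A_1$-singularities, see \cite{EHS12}. These are quotients by $\mu_2$. They are strongly $F$-regular and klt, but no quasi-\'etale cover removes them.
\end{remark}

\section{Preliminaries on flat bundles and local systems}\label{sec.prel}
\noindent Here we translate condition (ii) into a statement about finite group schemes, and we record a restriction on $p$-adic local systems. From now until Section \ref{sec.final}, the base field is $k=\ol{\bF}_p$. Over this field, numerically trivial line bundles on projective varieties are torsion.

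\subsection{Flat bundles}
A vector bundle on a projective variety is \emph{numerically flat} if it and its dual are nef. This can be tested after a finite surjective pull-back. On a smooth projective variety, such bundles are strongly semistable and have numerically trivial Chern classes. They are closed under extensions, and a morphism between two of them has constant rank and numerically flat kernel and cokernel \cite[Sections 4--5]{Lan11}.

Let $U$ be the regular locus of a normal projective variety, and let $o\in U(k)$. A vector bundle on $U$ is \emph{essentially finite} if it is associated with a torsor under a finite $k$-group scheme. Every vector bundle on $U$ has a finite-dimensional space of sections, so Nori's theory applies in the following form.

\begin{theorem}[\cite{Nor82}, {\cite[Sections 6--7]{BV15}}]\label{nori}
There are a profinite group scheme $\pi$ and a pointed $\pi$-torsor $\wt U\to U$ which is universal among pointed torsors under finite group schemes. The associated bundle functor is an exact tensor equivalence from the finite-dimensional representations of $\pi$ to the essentially finite bundles. In particular $H^0(\wt U,\cO)=k$. If $(U,o)$ is defined over $\bF_q$, then so are $\pi$ and $\wt U$.
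\end{theorem}

Since $k$ is perfect, $\pi=G\rtimes\Gamma$, where $G$ is the identity component and $\Gamma=\pi(k)$ is the \'etale fundamental group of $U$. The quotient $U^{\et}$ of $\wt U$ by $G$ is the universal pro-\'etale cover of $U$.

We say that a bundle on a normal variety is \emph{trivialized by a finite cover} if it becomes trivial on the normalization in some finite extension of the function field.

\begin{lemma}\label{finitecover}
A vector bundle $\cE$ on $U$ which is trivialized by a finite cover is essentially finite.
\end{lemma}
\begin{proof}
For some $a$, the bundle $F^{a*}\cE$ becomes trivial on the normalization $U_1$ of $U$ in a Galois extension, with group $\Sigma$. This group acts on $V=H^0(U_1,F^{a*}\cE)\simeq k^r$, where $r$ is the rank. Let $N$ be the kernel of the action. An element fixing a closed point acts trivially on the fibre at that point, so it lies in $N$. Thus $U_1/N\to U$ is a $\Sigma/N$-torsor, and $F^{a*}\cE$ is associated with $\Sigma/N\subset\GL_r$. The structure group of $\cE$ therefore reduces to the inverse image of $\Sigma/N$ under the Frobenius isogeny $F^a\colon\GL_r\to\GL_r$, which is finite.
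\end{proof}

\begin{lemma}\label{bounded}
Let $Y$ be a normal polarized projective variety of dimension at least two, and let $Y^\circ$ be an open set whose complement has codimension at least three. Let $\cE$ be a strongly semistable vector bundle on $Y^\circ$ whose restriction to a general complete intersection surface $S$ has $c_1\equiv0$ and $c_2=0$. Then $\cE$ is trivialized by a finite cover.
\end{lemma}
\begin{proof}
Let $\cE_a$ be the reflexive extension of $F^{a*}\cE$ to $Y$. By Riemann--Roch on $S$, the three leading coefficients of the Hilbert polynomial of $\cE_a$ are independent of $a$. Semistable reflexive sheaves with these three coefficients fixed form a bounded family \cite[Theorem 4.4]{Lan04}. Infinitely many of the $\cE_a$ are defined over a single finite field, so $\cE_a\simeq\cE_b$ for some $a<b$. By \cite{LS77}, the Frobenius-periodic bundle $F^{a*}\cE$ is trivial on a finite \'etale cover of $Y^\circ$.
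\end{proof}

\begin{proposition}\label{essfin}
Suppose that $X$ satisfies condition \textup{(ii)} of Theorem \ref{main}, and let $U=X_{\reg}$. Then $\Omega_U$ is trivialized by a finite cover, and $F^e_*\cO_U$ is essentially finite for every $e\geq1$.
\end{proposition}
\begin{proof}
When $\mu_{\max}(\Omega)\leq0$, semistable sheaves are strongly semistable \cite[Theorem 2.1]{MR83}; the proof takes place in codimension one, so it applies to $U$. Hence $\Omega_U$ is strongly semistable, and so is the pull-back of $\Omega_{\cU}$ to the variety $Y^\circ$ introduced after Definition \ref{def.orb}. By Lemma \ref{bounded}, we may enlarge $Y$ and assume that this pull-back is trivial.

The bundle $F^{e*}F^e_*\cO_{\cU}$ is filtered by the powers of the ideal of the diagonal. The graded pieces are truncated symmetric powers of $\Omega_{\cU}$, so they are associated with $\Omega_{\cU}$ through representations of $\GL_n$. The pull-back of $F^{e*}F^e_*\cO_{\cU}$ to $Y^\circ$ is thus an iterated extension of trivial bundles, and Lemma \ref{bounded} applies to it. It follows that $F^e_*\cO_U$ is trivialized by a finite cover, and we conclude by Lemma \ref{finitecover}.
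\end{proof}

\subsection{Local systems}
We use the following two results on $F$-isocrystals. The first one builds on work of L.~Lafforgue, Abe, Deligne, Drinfeld and Abe--Esnault.

\begin{theorem}[Theorem 0.1.1, \cite{Ked20}]\label{companions}
Let $\cE$ be an irreducible overconvergent $F$-isocrystal with $\ol{\bQ}_p$-coefficients and determinant of finite order, on a smooth variety over a finite field. Then its Frobenius characteristic polynomials at closed points have coefficients in a number field $L$. Their roots have absolute value $1$ at all archimedean places and at all finite places not above $p$. For each place $\lambda$ of $L$ above $p$, there is an irreducible overconvergent $F$-isocrystal with determinant of finite order which has the same characteristic polynomials, read at $\lambda$.
\end{theorem}

\begin{theorem}[\cite{Hyp26}]\label{slopes}
On a smooth projective variety with $\mu_{\max}(\Omega^1)\leq0$ over an algebraically closed field of positive characteristic, every $F$-isocrystal has constant slopes.
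\end{theorem}

\begin{proposition}\label{monodromy}
Let $X_0$ be a smooth projective geometrically connected variety over $\bF_q$ with numerically flat tangent bundle. In every continuous representation of $\pi_1(X_0)$ on a finite-dimensional $\bQ_p$-vector space, the geometric fundamental group acts on the semisimplification through a finite quotient.
\end{proposition}
\begin{proof}
It is enough to treat an absolutely irreducible representation $\rho$ over a finite extension of $\bQ_p$. Its determinant has finite order on the geometric fundamental group \cite[Theorem 2]{KL81}. After twisting by a character of $\operatorname{Gal}(k/\bF_q)$, we may assume that $\det\rho$ has finite order.

By \cite{Cre87}, $\rho$ corresponds to an irreducible unit-root $F$-isocrystal, which is overconvergent because $X_0$ is proper. Each of its companions in Theorem \ref{companions} has constant slopes by Theorem \ref{slopes}, and hence has a slope filtration \cite[Corollary 4.2]{Ked22}. Being irreducible with determinant of finite order, the companion has all slopes equal to zero. So the Frobenius eigenvalues of $\rho$ have absolute value $1$ at every place, and they are roots of unity. They lie in extensions of $\bQ_p$ of bounded degree, so only finitely many of them occur. By Chebotarev's theorem the character of $\rho$ takes finitely many values. By Burnside's theorem $\rho$ has finite image.
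\end{proof}

\section{Translations of the universal Nori cover}\label{sec.nori}
\noindent The aim of this section is to construct the group $\Pi$. We assume that $X$ satisfies condition (ii) of Theorem \ref{main}, and we put $U=X_{\reg}$. We fix a point $o\in U$, local coordinates $x_1,\dots,x_n$ at $o$, and a finite field $\bF_q$ over which all these data are defined.

\begin{proposition}\label{perfect}
The scheme $\wt U$ is the perfection of $U^{\et}$.
\end{proposition}
\begin{proof}
Let $Q$ be a finite quotient of $\pi$, let $P\to U$ be the corresponding torsor, and let $P'$ be the quotient of $P$ by the identity component of $Q$. For $e\gg0$, raising to the power $p^e$ gives a morphism of $\cO_U$-algebras
\[
\cO_P\longrightarrow F^e_*\cO_{P'}\simeq\cO_{P'}\otimes F^e_*\cO_U,
\]
where the isomorphism holds because $P'$ is \'etale over $U$. Both sides are essentially finite by Proposition \ref{essfin}. By Theorem \ref{nori}, the kernel corresponds to a proper $Q$-stable ideal of $\cO(Q)$, so it is zero. Hence $\cO_{\wt U}$ embeds in the perfection of $\cO_{U^{\et}}$.

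Conversely, the pull-back of the algebra $F^e_*\cO_U$ to $\wt U$ has the form $V\otimes_k\cO_{\wt U}$, where $V$ is its fibre at $o$. The residue map $V\to k$ gives a morphism of $\cO_U$-algebras $F^e_*\cO_U\to\cO_{\wt U}$. So local functions on $U$ acquire all their $p$-power roots on $\wt U$. Together with $\cO_{U^{\et}}$, these roots generate the perfection.
\end{proof}

Let $\Lambda=k[x_1^{1/p^\infty},\dots,x_n^{1/p^\infty}]$, and write $(x^s)$ for the ideal generated by $x_1^s,\dots,x_n^s$. We identify $G$ with its orbit through the base point of $\wt U$. This orbit is a fibre of $\wt U\to U^{\et}$, so $G=\Spec\Lambda/(x)$.

Let $\Phi$ denote the $k$-linear $q$-Frobenius of any scheme defined over $\bF_q$. By Proposition \ref{perfect} it is an automorphism of $\wt U$, and $\Phi(gy)=\Phi(g)\Phi(y)$ for $g\in\pi$ and $y\in\wt U$. For $e\in\bZ$ we set
\[
G_e=\Phi^{-e}(G)=\Spec\Lambda/(x^{q^e})\subset\wt U,
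\]
and we transport the group law of $G$, and its action on $\wt U$, by $\Phi^{-e}$. The inclusions $G_e\subset G_{e+1}$ are homomorphisms, compatible with these actions. The following properties are immediate.
\begin{itemize}
\item Each $G_e$ is isomorphic to $G=G_0$ and is normalized by $\Gamma$.
\item For $d\leq e$ we have $G_d\backslash G_e=\Spec k[x^{q^d}]/(x^{q^e})$, which has length $q^{n(e-d)}$.
\item Every open subgroup of $G$ contains $G_{-a}$ for $a\gg0$. Indeed, the augmentation ideal of a finite quotient of $G$ is finitely generated, so it lies in some $(x^{q^{-a}})$.
\end{itemize}

\begin{definition}
The \emph{group of translations} is $\Pi=\bigcup_eG_e=\Spf R$, where $R$ is the $(x)$-adic completion of $\Lambda$.
\end{definition}

Let $\wt X$ be the normalization of $X$ in $\wt U$. Over an affine open set $\Spec B\subset X$ it is $\Spec\wt B$, where $\wt B$ is the ring of functions on the inverse image of $U\cap\Spec B$ in $\wt U$. This is a perfect domain, integral over $B$. The actions of $\Gamma$ and of the $G_e$ extend to $\wt X$, and $\Gamma$ is transitive on the fibres of $\wt X\to X$.

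If $f\in\wt B$ is $G$-invariant, for instance if $f\in B$, then $f(gy)$ depends only on the class of $g$ in $G\backslash\Pi=\Spf k[[x]]$. This defines the \emph{Taylor expansion}
\[
\tau(f)=\sum_\alpha\tau_\alpha(f)\,x^\alpha\in\wt B[[x]],\qquad\tau_0(f)=f.
\]
The map $\tau$ is an injective ring homomorphism, and we extend it to fraction fields. Since $K_X$ is torsion, we can fix $m\geq1$ and a generator $\omega$ of $\cO_X(mK_X)$.

\begin{lemma}\label{taylor}
The Taylor expansion has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $e\geq0$, it induces an isomorphism of $\cO_{\wt U}$-algebras
\[
\cO_U\otimes_{\cO_U^{q^e}}\cO_{\wt U}\xrightarrow{\ \simeq\ }\cO_{\wt U}[x]/(x^{q^e}).
\]
\item If $\Spec B\subset U$, the series $\tau(f)-f$, for $f\in B$, generate the ideal $(x)$ of $\wt B[[x]]$.
\item There is a unit $\theta\in k[[x]]$ such that, if $f_1,\dots,f_n,h\in k(X)$ satisfy $(df_1\wedge\dots\wedge df_n)^{\otimes m}=h\,\omega$, then
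\begin{equation}\label{jacobian}
\det\bigl(\partial\tau(f_i)/\partial x_j\bigr)^m=\theta\,\tau(h).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The composite of $\wt U\to U^{\et}$ with $\Phi^e$ is a $G_e$-torsor. So $(g,y)\mapsto(gy,y)$ identifies $G_e\times\wt U$ with the fibre square of this composite. Dividing by the action of $G$ on the first factor, we get
\[
(G\backslash G_e)\times\wt U\simeq U^{\et}\times_{\Phi^e,U^{\et}}\wt U\simeq U\times_{\Phi^e,U}\wt U,
\]
where the second isomorphism holds because $U^{\et}\to U$ is pro-\'etale. This is (i). The elements $f\otimes1-1\otimes f$ generate the ideal of the diagonal, which corresponds to $(x)$. So (ii) follows from (i) and Nakayama's lemma.

For (iii), the pull-back of $\omega$ by $\tau$ has the form $\theta\,(dx_1\wedge\dots\wedge dx_n)^{\otimes m}$. The coefficients of $\theta$ are global functions on $\wt U$, hence constants, and $\theta(0)\neq0$ by (ii).
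\end{proof}

In what follows, a \emph{valued field} is an algebraically closed extension $K$ of $k$ which is complete for a nontrivial non-archimedean absolute value. We write $\cO_K$ for its ring of integers and $\fm_K$ for the maximal ideal. The continuous $k$-homomorphisms $R\to\cO_K$ form a group $\Pi(\cO_K)$. Since $K$ is perfect, $g\mapsto x(g)$ is a bijection from this group onto $\fm_K^n$. The group operations are given by convergent series in the $x_i^{1/p^j}$, so they are continuous.

An element $g\in\Pi(\cO_K)$ induces an automorphism $g^*$ of the completed tensor product $\wt B\,\widehat\otimes_k\,\cO_K$. It is the identity modulo $\fm_K$, and $g^*f=\sum\tau_\alpha(f)x(g)^\alpha$ when $f$ is $G$-invariant. In particular $\Pi(\cO_K)$ acts on $\wt X(\cO_K)$, which contains the set $\wt X(k)$ of closed points.

\section{Existence of a smooth quasi-\'etale cover}\label{sec.sing}
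\noindent We keep the notation of Section \ref{sec.nori} and prove the following result.

\begin{theorem}\label{smoothcover}
Suppose that $X$ satisfies condition \textup{(ii)} of Theorem \ref{main}, and that it is strongly $F$-regular or klt with a log resolution. Then $X$ has a smooth quasi-\'etale cover with numerically flat tangent bundle.
\end{theorem}

For a point $y\in\Spec\wt B$, not necessarily closed, let $\tau_y(f)\in\kappa(y)[[x]]$ be the series obtained by evaluating the coefficients of $\tau(f)$ at $y$. Let $J_y$ be the ideal generated by the series $\tau_y(f)-f(y)$ for $f\in B$. It is enough to let $f$ run through a finite set of generators of the algebra $B$.

\begin{definition}
The point $y$ is \emph{degenerate} if $J_y$ has infinite colength.
\end{definition}

The degenerate points form a closed subset of $\wt X$. Indeed, $y$ is nondegenerate if and only if $J_y+(x)^{N+1}$ has colength at most $N$ for some $N$, and this is an open condition. The image $Z\subset X$ of this subset is closed, and $Z\subset\Sing X$ by Lemma \ref{taylor}(ii).

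\begin{lemma}\label{stabilizer}
Let $y\in\wt X$ be a closed point and $K$ a valued field. If $y$ is nondegenerate, then its stabilizer in $\Pi(\cO_K)$ is trivial. If $y$ is degenerate, then its stabilizer contains nontrivial elements arbitrarily close to $1$.
\end{lemma}
\begin{proof}
If $hy=y$, then $x(h)$ is a common zero of $J_y$. This proves the first claim.

If $y$ is degenerate, there is a nonconstant local homomorphism $k[[x]]\to k[[u]]$ which kills $J_y$. Substituting small nonzero elements of $K$ for $u$, we obtain elements $h\neq1$, arbitrarily close to $1$, with $f(hy)=f(y)\in k$ for all $f\in B$. Since $\wt B$ is integral over $B$, the homomorphism $hy\colon\wt B\to\cO_K$ takes values in $k$. It therefore equals its reduction modulo $\fm_K$, which is $y$.
\end{proof}

\begin{proposition}\label{invariant}
Let $I\subset B$ be the radical ideal of $Z$. Then $\tau_\alpha(I)\subset\sqrt{I\wt B}$ for every $\alpha$.
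\end{proposition}
\begin{proof}
Let $y\in\Spec\wt B$ be a closed point lying over $Z$. The group $\Gamma$ normalizes $\Pi$ and is transitive on fibres, so Lemma \ref{stabilizer} shows that $y$ is degenerate.

Take any $g\in\Pi(\cO_K)$ and put $y'=gy$. The stabilizer of $y'$ is conjugate to that of $y$, so it also contains nontrivial elements arbitrarily close to $1$. Hence the series $\tau_{y'}(f)-f(y')\in\cO_K[[x]]$ have common zeros $\xi\neq0$ arbitrarily close to the origin.

Suppose that the ideal they generate in $K[[x]]$ contains $(x)^N$. Then every monomial of degree $N$ is a $K[x]$-linear combination of these series, plus a series of order at least $N+1$ with bounded coefficients. Evaluating at $\xi$ gives $|\xi|^N\leq C|\xi|^{N+1}$ with $C$ independent of $\xi$, which is impossible.

So the kernel of $y'\colon\wt B\to\cO_K$ is a degenerate point, and $f(gy)=0$ for all $f\in I$. As $g$ is arbitrary, $\tau_y(f)$ vanishes on $\fm_K^n$, and hence it is zero. Thus each $\tau_\alpha(f)$ vanishes at all closed points over $Z$. This proves the claim, because $\wt B$ is a Jacobson ring.
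\end{proof}

\begin{proposition}\label{nodeg}
If $X$ is strongly $F$-regular, or klt with a log resolution, then $Z=\emptyset$.
\end{proposition}
\begin{proof}
Suppose that $Z$ meets $\Spec B$, so that $0\neq I\neq B$.

Assume first that $X$ is strongly $F$-regular. Take $0\neq f\in I$. For some $e$ there is a $B^{q^e}$-linear map $\delta\colon B\to B$ with $\delta(f)=1$. Its $\cO_{\wt U}$-linear extension is a linear form on the left-hand side of Lemma \ref{taylor}(i), defined over $\Spec B$. The values $c_\alpha$ of this form on the monomials $x^\alpha$ lie in $\wt B$. Therefore
\[
1=\delta(f)=\sum c_\alpha\tau_\alpha(f)\in\sqrt{I\wt B}
\]
by Proposition \ref{invariant}. This is absurd, since $\wt B$ is integral over $B$.

Assume now that $\mu\colon Y\to X$ and $E$ are as in Definition \ref{def.sing}. Extend a divisorial valuation centred at a point of $Z\cap\Spec B$ to a real valuation $v$ of the fraction field of $\wt B$. It is nonnegative on $\wt B$ and positive on $\sqrt{I\wt B}$. For $r>0$ consider the Gauss valuation of $\wt B[[x]]$ and the valuation it induces on $k(X)$:
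\[
w_r\Bigl(\sum c_\alpha x^\alpha\Bigr)=\min_\alpha\bigl(v(c_\alpha)+r|\alpha|\bigr),\qquad v_r=w_r\circ\tau.
\]
Let $\mathfrak a\subset I$ be the radical ideal of $\Sing X$, and let $f\in\mathfrak a$. Every $v(\tau_\alpha(f))$ is positive by Proposition \ref{invariant}. So for each $N$ we have $v_r(f)\geq Nr$ once $r$ is small enough. As $\mathfrak a$ is finitely generated,
\begin{equation}\label{large}
v_r(\mathfrak a)/r\longrightarrow\infty\qquad\text{as }r\to0.
\end{equation}

Choose \'etale coordinates $f_1,\dots,f_n$ on $Y$ near the generic point of the centre of $v_r$, such that $f_1,\dots,f_s$ define the components $E_1,\dots,E_s$ of $E$ containing this centre. Then $(df_1\wedge\dots\wedge df_n)^{\otimes m}=h\omega$, where $h$ is a unit times $\prod_{i\leq s}f_i^{-ma_i}$. Each derivation $\partial/\partial x_j$ lowers $w_r$ by at most $r$, also on the fraction field, and $w_r(\theta)=0$. So \eqref{jacobian} gives
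\[
\sum_{i=1}^nv_r(f_i)-nr\leq-\sum_{i=1}^sa_iv_r(f_i),
\qquad\text{whence}\qquad
\sum_{i=1}^s(1+a_i)\,v_r(f_i)\leq nr.
\]
The zero set of $\mathfrak a\cO_Y$ lies in $E$, so $\cO_Y(-N_0E)\subset\mathfrak a\cO_Y$ over $\Spec B$ for some $N_0$. Let $\varepsilon>0$ be the least of the numbers $1+a_i$, taken over all components of $E$. Then $v_r(\mathfrak a)\leq N_0nr/\varepsilon$, which contradicts \eqref{large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smoothcover}]
Let $y\in\wt X$ be a closed point, with image $z\in X$. By Proposition \ref{nodeg}, the homomorphism $\tau_y\colon\widehat\cO_{X,z}\to k[[x]]$ is finite.

Let $X'$ be the normalization of $X$ in a finite Galois \'etale cover of $U$, and let $z'\in X'$ be the image of $y$. Functions on $X'$ are $G$-invariant, so $\tau_y$ extends to a finite homomorphism $\widehat\cO_{X',z'}\to k[[x]]$. It is injective, because its source is a normal domain of dimension $n$. As $X'$ varies, the images form a directed family of submodules of the finite $\widehat\cO_{X,z}$-module $k[[x]]$. So for all sufficiently large $X'$ they equal one normal subring $S\subset k[[x]]$. We claim that $S=k[[x]]$.

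Choose $f_1,\dots,f_n\in B$ with $df_1\wedge\dots\wedge df_n\neq0$. The function $h$ in \eqref{jacobian} is then a nonzero element of $B$, so $\tau_y(h)\neq0$. By \eqref{jacobian}, the Jacobian determinant of the $\tau_y(f_i)$ is nonzero. Hence $\Spec k[[x]]\to\Spec S$ is generically \'etale.

Suppose that its degree is greater than one. A formal arc in $\Spec S$ not contained in the branch locus then has two distinct lifts over a valued field. These lifts are elements $g\neq g'$ of $\Pi(\cO_K)$ such that $gy$ and $g'y$ have the same image in every $X'$. By Proposition \ref{perfect}, $\wt X$ is the perfection of the inverse limit of the $X'$. So $gy=g'y$, contrary to Lemma \ref{stabilizer}. The degree is therefore one, and $S=k[[x]]$ by normality.

We have shown that some Galois cover $X'$ is smooth over a neighbourhood of $z$. By purity, the same then holds for every larger cover. Since $X$ is quasi-compact, some $X'$ is smooth everywhere. By Proposition \ref{essfin}, $T_{X'}$ becomes trivial outside codimension two on a finite normal cover of $X'$. It is then trivial on the whole cover, so $T_{X'}$ is numerically flat.
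\end{proof}

\section{Proof of the main theorem}\label{sec.proof}
\noindent In view of Theorem \ref{smoothcover}, the main remaining task is to uniformize the smooth cover. We show that the abelianization of $G$ yields a nonzero $p$-divisible group, and we use this group to enlarge the Albanese variety by \'etale covers.

In Sections \ref{sec.torsion}--\ref{sec.albanese}, $X$ is a smooth projective variety over $\ol{\bF}_p$ with numerically flat tangent bundle. If $X$ is a curve, it is elliptic and Propositions \ref{irregular} and \ref{smoothcase} are trivial. So we assume $n\geq2$. Then condition (ii) holds, and Section \ref{sec.nori} applies with $U=X$.

\subsection{The $p$-th power map of $\Pi$}\label{sec.torsion}

\begin{proposition}\label{torsionfree}
For every valued field $K$, the group $\Pi(\cO_K)$ has no element of order $p$.
\end{proposition}
\begin{proof}
Suppose that $g$ has order $p$, and let $t\neq0$ generate the ideal $(x_1(g),\dots,x_n(g))$ of $\cO_K$. Let $C$ be the alternating \v Cech complex of $\cO_{\wt X}$ for a finite affine covering pulled back from $X$. Let $D$ be the $t$-adic completion of $C\otimes_k\cO_K$. The group $\langle g\rangle$ acts on the bounded complexes $D$ and $D[1/t]$, and it commutes with the $p$-th power map $\varphi$. For a complex $D'$ equipped with $\varphi$, write $P(D')$ for the cone of $\varphi-1$ shifted by $-1$. We compute the Tate hypercohomology of $\langle g\rangle$ with coefficients in $P(D)$ in two ways.

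By Lemma \ref{taylor}(ii), the elements $g^*f-f$ generate the ideal $(t)$ in each ring $\wt B\,\widehat\otimes\,\cO_K$. So $\langle g\rangle$ acts freely on the spectrum of each term of $D[1/t]$. Each such ring is then Galois over its invariants and contains an element of trace $1$. Its Tate cohomology therefore vanishes, and so does the Tate hypercohomology of $P(D[1/t])$.

Next, $D[1/t]/D=C\otimes_kK/\cO_K$. By Proposition \ref{perfect}, $H^j(C)$ is the direct limit of the groups $H^j(X',\cO)$ over finite \'etale covers $X'$ and over Frobenius. Since $X$ is proper, it is a union of finite-dimensional spaces on which Frobenius is bijective. Hence $H^j(C)=V^j\otimes_{\bF_p}k$, where $V^j$ is the space of Frobenius-fixed vectors. The cohomology of $D[1/t]/D$ is thus $V^j\otimes_{\bF_p}K/\cO_K$, with $\varphi$ acting on the second factor.

On $K/\cO_K$ the map $\varphi-1$ is surjective because $K$ is algebraically closed, and injective because $|a^p-a|>1$ whenever $|a|>1$. So $P(D)\to P(D[1/t])$ is a quasi-isomorphism, and the Tate hypercohomology of $P(D)$ is zero.

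On the other hand, let $\kappa$ be the residue field of $K$. Reduction modulo $\fm_K$, followed by evaluation at a closed point in one member of the covering, gives a morphism of complexes $D\to\kappa$. It commutes with $\varphi$, and it is $g$-invariant because $g^*$ is the identity modulo $\fm_K$. Together with the constant function $1$, it yields equivariant morphisms
\[
\bF_p\longrightarrow P(D)\longrightarrow P(\kappa)
\]
whose composite is a quasi-isomorphism. So the nonzero group $\widehat H^0(\bZ/p,\bF_p)$ injects into the Tate hypercohomology of $P(D)$, a contradiction.
\end{proof}

\begin{lemma}\label{modp}
Let $M$ be the abelianization of $G$. Then $M/pM$ is finite.
\end{lemma}
\begin{proof}
Let $\psi\colon R\to R$ be the ring homomorphism induced by $g\mapsto g^p$, and put $f_i=\psi(x_i)\in(x)$.

We first show that $(x)^N\subset(f)$ for some $N$. Otherwise there is a prime $\mathfrak p\supset(f)$ not containing $(x)$. Let $V$ be a valuation ring dominating the local domain $R/\mathfrak p$, and write $(x)V=tV$. The localization of $V/\bigcap_jt^jV$ at the radical of $(t)$ is a valuation ring of rank one in which $t$ is a nonzero nonunit. Embedding it in a valued field gives $g\in\Pi(\cO_K)$ with $g\neq1$ and $g^p=1$. This contradicts Proposition \ref{torsionfree}.

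Next we show that $\psi$ induces an injection $\Lambda/(x)\to R/(f)$. If not, the kernel contains the socle monomial $(x_1\cdots x_n)^{1-1/d}$ of $k[x^{1/d}]/(x)$, for some power $d$ of $p$. Raising to the power $d$ gives
\begin{equation}\label{monomial}
(f_1\cdots f_n)^{d-1}\in(f_1^d,\dots,f_n^d).
\end{equation}
Fix $N'>nNd$. Relation \eqref{monomial} and the inclusion $(x)^N\subset(f)$ involve finitely many elements of $R$. Modulo $(x)^{N'}$, they all lie in a regular local ring $S=k[[x^{1/d'}]]$, with $d'$ a power of $p$. Let $f_i'\in S$ be congruent to $f_i$. The map $S/(x)^{N'}\to R/(x)^{N'}$ is injective, so Nakayama's lemma gives $(x)^N\subset(f')$ in $S$. Thus $f'$ is a regular sequence, and $(x)^{N'}\subset(f'^{\,d})$. Hence \eqref{monomial} holds for $f'$ in $S$, which is impossible for a regular sequence.

Choose $c$ with $q^c\geq N$. Taking roots in the perfect ring $R$, the two facts just proved give
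\[
\psi^{-1}\bigl((x)\bigr)\subset\psi^{-1}\bigl((f^{q^{-c}})\bigr)=(x^{q^{-c}}).
\]
A function on $G$ which comes from the augmentation ideal of $M/pM$ is killed by $\psi$. So it vanishes on $G_{-c}$. Hence $G_{-c}$ maps trivially to $M/pM$, and $M/pM$ is finite.
\end{proof}

\subsection{The abelianization of $G$}

\begin{lemma}\label{nilpotent}
If the abelianization of $G$ is finite, then the finite nilpotent quotients of $G$ have bounded order.
\end{lemma}
\begin{proof}
The derived subgroup of $G$ contains $G_{-b}$ for some $b$. Transporting by $\Phi$, the derived subgroup of $G_e$ contains $G_{e-b}$ for every $e$. So the $j$-th derived subgroup $G^{(j)}$ contains $G_{-bj}$, and its index is at most $q^{nbj}$.

Let $Q$ be a finite nilpotent quotient, with lower central series $\gamma_i(Q)$. The three subgroup lemma holds for group schemes, since centralizers are closed subgroups. Hence $Q^{(j)}\subset\gamma_{2^j}(Q)$. If $Q^{(j)}\neq1$, then the first $2^j$ terms of the lower central series are distinct, and so $p^{2^j-1}\leq q^{nbj}$. Fix $j$ for which this inequality fails. Then $Q^{(j)}=1$, and $Q$ has order at most $q^{nbj}$.
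\end{proof}

\begin{lemma}\label{formal}
Let $\fG$ be a formal group over $k$ whose ring is a complete noetherian local domain of positive dimension. If the $p$-th power map of $\fG$ is finite, then $\fG$ has a commutative quotient of positive dimension.
\end{lemma}
\begin{proof}
We may assume that $\fG$ is not commutative. Conjugation on $\cO(\fG)/\fm^j$ then gives, for some $j$, a nontrivial representation $\rho\colon\fG\to\GL_r$. By \cite[Expos\'e VII$_{\mathrm B}$]{SGA3}, the quotient $\fH=\fG/\ker\rho$ is a closed formal subgroup of $\GL_r$, and $\fG\to\fH$ is faithfully flat. Moreover $\fH$ is reduced and nontrivial, so it is formally smooth of positive dimension.

Let $\mathfrak N\subset\fH$ be the closed subscheme on which the characteristic polynomial equals $(T-1)^r$. If $p^a\geq r$, then by the Cayley--Hamilton theorem the finite map $g\mapsto g^{p^a}$ sends $\rho^{-1}(\mathfrak N)$ into $\ker\rho$. By flatness, $\dim\rho^{-1}(\mathfrak N)=\dim\mathfrak N+\dim\ker\rho$. So $\dim\mathfrak N=0$.

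It follows that $\cO(\fH)$ is finite over the closed subring generated by the coefficients of the characteristic polynomial. These coefficients are invariant under conjugation. So, for $f\in\cO(\fH)$, the function $f(ghg^{-1})$ is integral over the ring of functions of $h$. It is a power series in the coordinates of $g$, and a field is algebraically closed in any power series ring over it. Hence $f(ghg^{-1})$ does not depend on $g$, and $\fH$ is commutative.
\end{proof}

\begin{proposition}\label{abelianization}
The abelianization $M$ of $G$ is infinite.
\end{proposition}
\begin{proof}
Suppose that $M$ is finite. For $e\geq1$, the group $G_e$ acts by right multiplication on $G\backslash G_e=\Spec k[x]/(x^{q^e})$. Let $N_e$ be the kernel of this action. It is normal in $G_e$, and $N_{e+1}\subset N_e\subset G$.

The subgroup $G$ fixes the origin. Its representation on $(x)/(x)^2$ is independent of $e$, and is trivial on some $G_{-a}$. Then $G_{-a}$ acts trivially on every $(x)^j/(x)^{j+1}$. So it acts on $G\backslash G_e$ through a finite unipotent, hence nilpotent, quotient. By Lemma \ref{nilpotent} applied to $G_{-a}\simeq G$, the index of $N_e$ in $G$ is bounded. The $N_e$ therefore stabilize to an open subgroup $N\subset G$ which is normal in every $G_e$. Choose $b$ with $G_{-b}\subset N$.

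Consider the formal group $\fG=\bigcup_eG_e/N$. Its ring satisfies
\[
k[[x]]\subset\cO(\fG)\subset k[[x^{q^{-b}}]].
\]
So it is a complete noetherian local domain of dimension $n$, and $\fG(\cO_K)=\Pi(\cO_K)$ for every valued field $K$. By Proposition \ref{torsionfree}, the fibre of the $p$-th power map over the identity contains no nonconstant formal arc. Hence this map is finite, and Lemma \ref{formal} gives a commutative quotient $\fH$ of positive dimension.

Now $\fH$ is the increasing union of the images of the groups $G_e\simeq G$. These images are commutative, so their orders are at most the order of $M$. This is a contradiction.
\end{proof}

\subsection{The Albanese morphism}\label{sec.albanese}
We write $b_1$ for the first $\ell$-adic Betti number, where $\ell\neq p$. It is twice the dimension of the Albanese variety.

\begin{proposition}\label{irregular}
There is an open subgroup $\Gamma'\subset\Gamma$, containing the centralizer of $G$ in $\Gamma$, such that the corresponding \'etale cover $X'$ has $b_1(X')>0$.
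\end{proposition}
\begin{proof}
The groups $p^iM/p^{i+1}M$ are finite by Lemma \ref{modp}, and their orders do not increase with $i$. They are nontrivial, because $M$ is infinite and $\bigcap_ip^iM=0$. Choose $i$ from which the orders are constant, and set $M_1=p^iM$. This is a $\Gamma$-equivariant quotient of $M$. The groups $M_1/p^jM_1$, with transition maps given by multiplication by $p$, form a nonzero $p$-divisible group $\cH$. The ring $\End(M_1)=\End(\cH)$ is a free $\bZ_p$-module of finite rank.

The action of $\Gamma$ on $G$ gives a continuous homomorphism $\rho\colon\Gamma\to\Aut(\cH)$, whose kernel contains the centralizer of $G$. All of this is defined over $\bF_q$ by Theorem \ref{nori}. Let $X_0$ be the model of $X$ over $\bF_q$. The action of $\Gamma$ by conjugation and the Galois action combine into a continuous representation of $\pi_1(X_0)=\Gamma\rtimes\operatorname{Gal}(k/\bF_q)$ on $\End(\cH)\otimes\bQ_p$.

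By Proposition \ref{monodromy}, an open subgroup of $\rho(\Gamma)$ acts unipotently by conjugation. This subgroup is a central extension of a unipotent group, so it is solvable. If $\rho(\Gamma)$ is infinite, the closed derived series of this subgroup has a first infinite quotient. So some open subgroup $\Gamma'\supset\ker\rho$ has an infinite abelian quotient. If $\rho(\Gamma)$ is finite, we take $\Gamma'=\ker\rho$, and then $G\rtimes\Gamma'$ surjects onto $M_1$.

In both cases the structure group $G\rtimes\Gamma'$ of $\wt X\to X'$ has finite commutative quotients $Q$ of unbounded order. The induced $Q$-torsor is classified by a homomorphism from the Cartier dual of $Q$ to $\Pic^\tau_{X'}$. This homomorphism is injective. Indeed, a nontrivial kernel would give a nontrivial quotient of $Q$ whose torsor is trivial, contradicting $H^0(\wt X,\cO)=k$. So the group scheme $\Pic^\tau_{X'}$, which is of finite type, has positive dimension.
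\end{proof}

\begin{proposition}\label{smoothcase}
The variety $X$ has a finite \'etale cover which is an abelian variety.
\end{proposition}
\begin{proof}
The Albanese morphism of a smooth projective variety with nef anticanonical divisor is surjective \cite{EP23}. So $b_1\leq2n$ on all connected finite \'etale covers of $X$. Replacing $X$ by such a cover, we may assume that $b_1(X)=2g$ is maximal. Let $a\colon X\to A$ be the Albanese morphism, and suppose that $g<n$.

We first make $a$ smooth. Its differential has constant rank, so $\cF=\ker(da)$ is a numerically flat subbundle of $T_X$, closed under brackets and $p$-th powers. The quotient $u\colon X\to X_1=X/\cF$ is a finite purely inseparable morphism onto a smooth variety, and $a$ factors through it. There is an exact sequence
\[
0\to\cF\to T_X\to u^*T_{X_1}\to F^*\cF\to0,
\]
see \cite{Eke87} and \cite[Section 3.1]{KW20}. So $T_{X_1}$ is numerically flat.

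The function field of $X_1$ is $k(X)^p\,k(A)$. After $j$ such steps we reach the field $k(X)^{p^j}k(A)$, which is separable over $k(A)$ for $j\gg0$. The differential of the map to $A$ is then generically surjective, and hence surjective. We have obtained a universal homeomorphism $X\to Y$ such that $T_Y$ is numerically flat and $Y\to A$ is smooth.

Let $W$ be a connected component of a fibre of $Y\to A$. It is smooth of dimension $n-g>0$, and $T_W$ is numerically flat. We claim that there is a connected \'etale cover $Y'\to Y$ in which a component $W'$ of the inverse image of $W$ has $b_1(W')>0$. This is clear if $W$ is a curve.

Otherwise, choose the base point on $W$ and coordinates on $Y$ adapted to $W$. The description $G=\Spec\Lambda/(x)$ shows that the homomorphism $G(W)\to G(Y)$ between the connected parts of the Nori group schemes is a closed immersion. So the kernel of $\pi_1(W)\to\pi_1(Y)$ centralizes $G(W)$. The open subgroup of $\pi_1(W)$ given by Proposition \ref{irregular} therefore contains this kernel. By compactness it contains the inverse image of an open normal subgroup of $\pi_1(Y)$, and the claim follows.

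Let $f\colon Y'\to A'$ be the Stein factorization of $Y'\to A$. The morphism $f$ is smooth, $W'$ is one of its fibres, and $A'$ is an abelian variety of dimension $g$. The geometric monodromy group of $R^1f_*\bQ_\ell$ has semisimple identity component \cite[1.3.8 and 3.4.13]{Del80}. It is commutative because $\pi_1(A')$ is, so it is finite. After an \'etale base change we may assume that it is trivial.

The map $H^2(A',\bQ_\ell)\to H^2(Y',\bQ_\ell)$ is injective, since $f$ is a surjection of smooth projective varieties. The Leray spectral sequence thus gives $b_1(Y')=2g+b_1(W')>2g$. As $X\to Y$ is a universal homeomorphism, the \'etale cover $X\times_YY'$ of $X$ has the same Betti number. This contradicts the maximality of $g$.

Hence $g=n$, and $a$ is generically finite. Moreover $\kappa(X)=0$, because $K_X$ is torsion. By \cite{HPZ19}, a smooth projective variety with these two properties is birational to an abelian variety. So $a$ is a birational morphism, and $K_X$ is represented by an effective divisor whose support is the exceptional locus. Since $K_X\equiv0$, the morphism $a$ is an isomorphism.
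\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec.final}
We now allow the base field $k$ to be any algebraically closed field of characteristic $p$.

\begin{proof}[Proof of Theorem \ref{main}]
The implication (i) $\Rightarrow$ (ii) is Proposition \ref{easy}. Over $k_0=\ol{\bF}_p$, the converse follows from Theorem \ref{smoothcover} and Proposition \ref{smoothcase}. We reduce the general case to this one.

Spread out $X$, $H$, the stack $\cU$ and the data defining $\hat c_2$ over a smooth $k_0$-variety $S$ with $k_0(S)\subset k$. After shrinking $S$, the family is flat and its closed fibres are normal and satisfy (ii), since semistability is an open condition. We may also assume that they satisfy the hypothesis on singularities. In the klt case one spreads out the log resolution. In the other case one spreads out finitely many splittings of the relative Frobenius. This suffices because strong $F$-regularity of a domain $B$ can be tested on one nonzero element $f$ such that $B[1/f]$ is regular \cite[Theorem 3.3]{HH89}.

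Choose a closed point $s\in S$ and an injective local homomorphism $\cO_{S,s}\to V=k_0[[u]]$. Let $X_V$ and $\cU_V$ be the resulting families. The special fibre has a quasi-\'etale abelian cover $A\to X_s$. Let $j\colon A^\circ\to A$ be the inclusion of the inverse image of $X_s^\circ$.

By purity, the restriction of the cover to $(X_s)_{\reg}$ extends to a finite \'etale cover of $\cU_s$. This extension is a smooth stack, isomorphic in codimension one to its smooth coarse space $A^\circ$. By purity again it equals $A^\circ$. So $A^\circ\to\cU_s$ is finite \'etale, and it lifts uniquely over each $V/u^i$ to a flat deformation $A_i^\circ$.

The complement of $A^\circ$ in $A$ has codimension at least three. Hence $j_*\cO_{A^\circ}=\cO_A$ and $R^1j_*\cO_{A^\circ}=0$. So the sheaves $j_*\cO_{A_i^\circ}$ define compatible flat deformations of $A$, finite over $X_V\otimes V/u^i$. By Grothendieck's existence theorem they come from a finite morphism $A_V\to X_V$, with $A_V$ smooth and projective over $V$.

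By \cite[Theorem 6.14]{MFK94}, $A_V$ is an abelian scheme. The locus where $A_V\to X_V$ is not \'etale is proper over $V$ and has codimension at least two in the special fibre. So it has codimension at least two in the generic fibre as well. Thus $X$ has a quasi-\'etale abelian cover over an algebraically closed extension of $k$. Spreading out this cover over a $k$-variety and taking a general closed fibre gives one over $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Condition (ii) holds, so $X=A/\Sigma$ as in Proposition \ref{easy}. The $n$ vector fields trivializing $T_X$ lift to independent $\Sigma$-invariant vector fields on $A$. Hence $\Sigma$ acts trivially on $\operatorname{Lie}A$. We conclude by a standard degree computation, compare \cite{Jos16,RS25}.

Suppose that the group of linear parts of $\Sigma$ contains an element $\sigma$ of prime order $\ell$, possibly equal to $p$. On the nonzero abelian variety $A_1=(\sigma-1)A$ we have $1+\sigma+\dots+\sigma^{\ell-1}=0$. So $\sigma-1$ restricts to an isogeny of $A_1$ of degree $\ell^{2\dim A_1/(\ell-1)}$. Its differential vanishes, so it factors through Frobenius and its degree is divisible by $p^{\dim A_1}$. This forces $\ell=p\leq3$. For $p\geq5$ the group $\Sigma$ therefore consists of translations, and $X$ is an abelian variety.
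\end{proof}

\end{document}
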